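# Arnold diffusion and the Hausdorff dimension of oscillatory motions in the planar three-body problem with arbitrary masses

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove two theorems on the planar Newtonian three-body problem, for every choice of positive masses. First, on each negative energy level with large angular momentum, there is an orbit along which the eccentricity of the inner binary passes infinitely often from nearly 0 to nearly 1 and back. Its limit sets contain all but an arbitrarily small fraction of the ellipses of a given orientation. Second, the oscillatory motions have full Hausdorff dimension in phase space, and so do the completely captured motions. Both results rest on a new estimate for the exponentially small splitting of the parabolic manifolds at arbitrary eccentricity.

## 1. Introduction

### Results

Let $q=q_1-q_0$, and let $Q$ be the position of the third body relative to the centre of mass of the first two. Fix the energy $h<0$ and the total angular momentum $\Theta$.

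When the third body is at rest at infinity, the binary moves on a Kepler ellipse whose semimajor axis is determined by $h$. We label this ellipse by $z=(g,\Gamma)$. Here $g$ is the angle of its pericentre, measured from $-Q$, and $\Gamma\in[-L_0,L_0]$ is its angular momentum. Its eccentricity is $\mathsf e=(1-\Gamma^2/L_0^2)^{1/2}$.

An orbit *accumulates at infinity on $z$ in the future* if, along a sequence of times tending to $+\infty$, we have $|Q|\to\infty$, $\dot Q\to0$, and the osculating ellipse of the binary tends to $z$. In McGehee's compactification, this means that the $\omega$-limit set contains the periodic orbit at infinity labelled by $z$. The definition for the past is the same.

**Theorem A.** Let $m_0,m_1,m_2>0$ and $h<0$. Let $\mathcal I$ be a compact interval in $(0,L_0)$ or in $(-L_0,0)$. For every sufficiently large $\Theta$ there are

- an open set $\mathcal G\subset\mathbb T\times\mathcal I$ whose complement has area at most $e^{-\sqrt\Theta}$, and
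- a collision-free orbit, oscillatory in both time directions,

such that the orbit accumulates at infinity on every $z\in\mathcal G$, both in the future and in the past.

In particular, given $\delta>0$, for all large $\Theta$ there is an orbit with $\liminf\mathsf e<\delta$ and $\limsup\mathsf e>1-\delta$.

Along these orbits the system is an $O(\Theta^{-6})$ perturbation of two uncoupled Kepler problems, for which $\Gamma$ is an action variable. So Theorem A gives Arnold diffusion over a distance independent of the size of the perturbation.

Write $OS^\pm$, $B^\pm$ and $HE^\pm$ for Chazy's classes of oscillatory, bounded and hyperbolic-elliptic motions in the future ($+$) and the past ($-$). A motion is oscillatory if the diameter of the configuration has infinite limsup and finite liminf.

**Theorem B.** For all $m_0,m_1,m_2>0$ and all $X,Y\in\{OS,B,HE\}$, the set $X^-\cap Y^+$ has Hausdorff dimension 12, the dimension of the phase space. On the five-dimensional reduced level $(h,\Theta)$, its dimension tends to 5 as $\Theta\to\infty$.

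Kolmogorov's conjecture, as recorded by Alekseev, says that $OS^-\cap OS^+$ has measure zero. The mixed classes, such as complete capture $HE^-\cap B^+$, are known to have measure zero; see [GK] for the history. Theorem B shows that none of these sets is small in dimension.

We do not decide Kolmogorov's conjecture, and we do not treat the spatial problem. Theorem A omits neighbourhoods of the circular and the degenerate ellipses.

### Previous results

Oscillatory motions were found by Sitnikov [Si] and Alekseev [Al] in symmetric spatial problems. In the plane, they were constructed by Moeckel [Mo] for an open set of masses, and by Guardia, Martín and Seara [GMS] in the restricted circular problem for all mass ratios. Guardia, Martín, Paradela and Seara [GMPS] proved that the classes in Theorem B are nonempty when the masses are not all equal. Their binary is nearly circular.

Guardia and Paradela [GP] constructed a symplectic blender for $m_0\ne m_1$. They obtained an orbit that accumulates on an open set of ellipses, all of eccentricity exponentially small in $\Theta^3$. They identify the splitting of the parabolic manifolds away from circular binaries as the obstacle to a global statement. Theorem A overcomes this obstacle.

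Arnold [Ar] expected his instability mechanism to apply to the three-body problem. Diffusion has been proved in restricted problems with nearly circular primaries [DKRS, GPS] and in the four-body problem [CFG]. Capiński and Gidea [CG] proved it in the full three-body problem with one small mass, with computer assistance. To my knowledge, no drift of order one was known for three comparable masses.

Gorodetski and Kaloshin [GK] proved full dimension of the oscillatory set in the Sitnikov problem and in the restricted circular problem. Their result holds for Baire generic parameters in certain open sets; see also [GaMP]. Theorem B concerns the unrestricted problem and all masses.

### Method

We never compute the splitting for a real ellipse. Instead we rotate the ellipse by an imaginary angle of size $\log\Theta$. There the first harmonic of the splitting is asymptotic to an explicit entire function, and this function has zeros. Complex analysis then shows that the amplitude of the splitting cannot be nearly constant along any real level curve of the averaged dynamics. This is what diffusion requires.

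We borrow several ideas:

- Lazutkin's analysis near complex singularities;
- scattering maps [DLS], and their comparison through an interpolating Hamiltonian [GPS];
- the analytic Lagrange multiplier of Berti and Bolle [BB];
- the sparse insertion of long excursions [GK].

Section 9 plays the role of the blender of [GP]. Section 10 is modelled on the thick horseshoes of the standard map [Du].

### Conventions

Put
$$R=\Theta^3/3,\qquad \epsilon=e^{-R}.$$
Constants $c,C>0$ do not depend on $\Theta$, and $o(1)$ refers to $\Theta\to\infty$. We write $O_*(a)$ for a quantity bounded by $\epsilon^{-o(1)}|a|$.

The variable $\Gamma$ ranges over a complex neighbourhood of an interval slightly larger than $\mathcal I$. We shrink complex domains finitely many times in order to use Cauchy estimates. On complex phase space, $\bar q$, $\bar Q$ and $\bar U$ denote the analytic continuations of the conjugates. We write $X_K=K_\Gamma\partial_g-K_g\partial_\Gamma$.

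## 2. Two charts

Normalize $m_0+m_1+m_2=1$ and divide the Lagrangian by the reduced mass of $Q$. Put $a_j=m_j/(m_0+m_1)$, $\nu_0=-a_1$ and $\nu_1=a_0$. Identify the plane with $\mathbb C$ and write $Q=U^2$. The Hamiltonian is $-k_0/(2L^2)+E+V$, where $k_0>0$ is a constant, $E=\frac12|\dot Q|^2-1/|Q|$, and
$$V=\frac1{U\bar U}\Big[1-\sum_{j=0,1}a_j\Big(1-\frac{\nu_jq}{Q}\Big)^{-1/2}\Big(1-\frac{\nu_j\bar q}{\bar Q}\Big)^{-1/2}\Big].\tag{2.1}$$
The bracket vanishes to second order, because $\sum a_j\nu_j=0$.

We use Delaunay variables $(\ell,L,g_1,\Gamma)$ for the binary:
$$q=e^{ig_1}\hat q,\qquad \hat q=\mathsf a\big(\cos u-\mathsf e+i(\Gamma/L)\sin u\big),\qquad \ell=u-\mathsf e\sin u.$$
By scaling, we choose $h=-k_0/(2L_0^2)$ with $L_0^3=k_0$.

Let $G=\Theta-\Gamma$ be the angular momentum of $Q$. Put $\operatorname{sh}s=\sinh(s\sqrt{E/2})/\sqrt{E/2}$ and $\operatorname{ch}s=\cosh(s\sqrt{E/2})$. Kepler motions solve $U''=\frac E2U$, with time element $U\bar U\,ds$. We parametrize them in two ways.

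**Chart I** consists of the classical elements: the time $\tau$ since pericentre, $E$, the angle $\varpi$ of the pericentre, and $G$. Explicitly,
$$U=e^{i\varpi/2}\Big(\frac G\rho\operatorname{ch}s+\frac{i\rho}2\operatorname{sh}s\Big),\qquad \rho^2=1+\sqrt{1+2EG^2},\qquad \tau=\int_0^sU\bar U.$$

**Chart II** measures time from the complex collision $U=0$:
$$U=\mathsf A\operatorname{sh}s,\qquad \bar U=\mathsf A^{-1}\big(\tfrac12\operatorname{sh}s+iG\operatorname{ch}s\big),\qquad \mathsf A^2=-\tfrac12e^{i\varpi},\qquad t=\int_0^sU\bar U.$$
This chart is also canonical. Indeed, the flows of $E$ and $G$ translate $t$ and $\varpi$. The symplectic form $2(d\bar U'\wedge dU+dU'\wedge d\bar U)$ vanishes on $\{t=0,\ \varpi=\text{const}\}$, where $U$ and $U'$ are constant.

For $|E|\le c\Theta^{-2}$ we have $\tau=t+iG^3/3+O(\Theta^5E)$, and the two angles $\varpi$ differ by $O(\Theta^2E)$. To see this, compare the formulas at $E=0$ and use Kepler scaling.

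In either chart put $g=g_1-\varpi$. Replace $E$ by
$$J=L_0-\sqrt{k_0/(2(E-h))}=E+O(E^2),$$
and multiply $\tau$ or $t$ by $dE/dJ$, keeping its name. Solve the energy equation for $L$ and use $\ell$ as time. The resulting Hamiltonian is
$$L_0-L=J+W(t,J,z,\ell),\qquad z=(g,\Gamma),\qquad W=V\cdot\big(1+O(|E|+|V|)\big).$$
Its equations are $t'=1+W_J$, $J'=-W_t$, $z'=X_W$, with $\tau$ in place of $t$ in chart I. **The time $\ell$ is always real.**

For $J<0$, a full revolution of $Q$ increases $\tau$ by $T(J)\sim2\pi(-2J)^{-3/2}$.

**Lemma 1.** The function $W$ is holomorphic and satisfies the following bounds.

(I) Fix $\kappa>0$ and put $r=|\tau|+\Theta^3$. In chart I,
$$|W|\le Ce^{2|\operatorname{Im}g|}r^{-2}$$
for $|\operatorname{Im}\tau|<(1-\kappa)R+\frac12|\operatorname{Re}\tau|$, $|J|<cr^{-2/3}$ and $|\operatorname{Im}g|\le\log\Theta+2$. The bound also holds within distance $cr$ in $\tau$, and $cr^{-2/3}$ in $J$, of the real points with $-2\Theta^{-3}\le J\le0$ and $|\tau|\le\frac34T(J)$.

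(II) Put $w=\Theta e^{ig}$ and $x=|w|$, and suppose $\frac13\le x\le3\Theta^2$. Let $d=Mx^{6/5}$, with $M$ a large constant, and put $r=|t|$. In chart II,
$$|W|\le C\Theta^{-1/2}x^2r^{-5/2}+C\Theta^2r^{-1/2}(r+\Theta^3)^{-3/2}$$
for $r>d$, $-\frac32R-\frac12|\operatorname{Re}t|<\operatorname{Im}t<\frac12|\operatorname{Re}t|$ and $|J|<cr^{-2/3}$.

*Proof.* Take $\varpi=0$.

(I) At $E=0$ we have $\tau=G^2s/2+s^3/6$, whose critical values are $\pm iG^3/3$. Use Kepler scaling to make $r=1$. The sets in question then lie in compact sets, which include the limit $G=0$, near which $U$ and $\bar U$ are holomorphic and nonzero. Thus $|U|\asymp|\bar U|\asymp r^{1/3}$, and (2.1) gives the bound.

(II) At $E=0$ we have $t=s^2(s+3iG)/6$, with critical values $0$ and $-2iG^3/3$. Take the branch through $s=-iG$. By scaling and compactness, $|s+2iG|\asymp|s+3iG|\asymp|s|+\Theta$ on it. With $r_1=r+\Theta^3$, this gives
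$$|Q|\asymp|s|^2\asymp r\,r_1^{-1/3},\qquad |\bar Q|\asymp r_1^{2/3}.$$
Since $|Es^2|$ is small, Rouché's theorem extends these relations to $E\ne0$. Now $|q|\le Cx/\Theta$ and $|\bar q|\le C\Theta$, so $|q/Q|\le C/M+C/\Theta$ and $|\bar q/\bar Q|\le C/\Theta$. Hence
$$|V|\le Cr^{-1/2}r_1^{-1/6}\big(x^2\Theta^{-2}r^{-2}r_1^{2/3}+\Theta^2r_1^{-4/3}\big),$$
which implies the bound. ∎

## 3. The parabolic manifolds

Both bounds have the form $|W|\le\mu(r)$, where $r^{1/2}\mu$ decreases, $\mu(r/2)\le C\mu(r)$, and
$$\int\mu\,dr=o(1),\qquad\int r^{2/3}\mu\,dr<\infty.$$
In chart I these integrals are $O(\Theta^{-1})$ and $O(\Theta)$. In chart II they are $O(\Theta^{-1/10})$ and $O(\Theta+d)$.

**Lemma 2.** Assume such a bound. Consider points with $\pm\operatorname{Re}t\ge-r/2$ whose horizontal ray in the direction $\pm$ stays at distance at least $cr$ from the boundary of the domain. Over these points there is an invariant graph $J=J_\pm(t,z,\ell)$ on which, as $\ell\to\pm\infty$,
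$$J\to0,\qquad z\to z_\pm,\qquad\ell-t\to\phi_\pm.$$
The functions $J_\pm,z_\pm,\phi_\pm$ are holomorphic in $(t,z)$ and in any holomorphic parameters. They satisfy
$$|J_\pm|\le C\mu(r),\qquad|z_\pm-z|\le C\int_r^\infty\mu,\qquad|\phi_\pm-\ell+t|\le C\int_r^\infty r^{2/3}\mu.$$
Along every solution in the domain, $y_\pm=J-J_\pm$ satisfies
$$y_\pm'=O(\mu r^{-1/3})\,y_\pm,\tag{3.1}$$
with a holomorphic coefficient.

*Proof.* Cauchy's estimates give $|W_J|\le C\mu r^{2/3}$, $|W_t|\le C\mu/r$ and $|X_W|\le C\mu$. Also $r\mu(r)=o(1)$. For the sign $+$ and initial time $0$, consider
$$t=t_0+\ell+\int_0^\ell W_J,\qquad J=\int_\ell^\infty W_t,\qquad z=z_0+\int_0^\ell X_W.$$
Use the norm $\sup\big(|t-t_0-\ell|/r+r^{2/3}|J|+|z-z_0|\big)$, with $r$ evaluated at $t_0+\ell$. The right side maps a ball of radius $c$ holomorphically into a ball of radius $o(1)$. It is therefore a contraction on the ball of radius $c/2$. This gives existence, holomorphy and the bounds. Uniqueness gives invariance and compatibility with the shift $\ell\mapsto\ell+2\pi$.

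Next,
$$y_+'=-W_t-\partial_\ell J_+-(1+W_J)\partial_tJ_+-\partial_zJ_+\cdot X_W.$$
This vanishes at $J=J_+$. Its derivative in $J$ is $O(\mu r^{-1/3}+\mu^2r^{2/3})=O(\mu r^{-1/3})$, which proves (3.1). ∎

In chart I, fix a time $\ell$ and consider the region $|\operatorname{Re}\tau|\le R/10$. There we use $(\phi,z):=(\phi_-,z_-)$ and $y_-$ as coordinates. The passage through pericentre is described by two functions:
$$y_+=y_-+\Delta(\phi,z),\qquad z_+=\tilde Z(\phi,z),\tag{3.2}$$
where $\Delta=J_--J_+$.

## 4. A periodic splitting function

The functions in (3.2) depend on the time at which they are evaluated, and they are not exactly periodic in $\phi$. We replace them by periodic ones.

**Proposition 3.** There are functions $\lambda$, $Z$ and $\theta-\phi$ of $(\phi,z)$ that are $2\pi$-periodic in $\phi$ and real for real arguments. For each fixed $\kappa>0$ and large $\Theta$, they are holomorphic for $|\operatorname{Im}\phi|\le(1-\kappa)R$ and $|\operatorname{Im}g|\le\log\Theta+1$. For $|\operatorname{Im}\phi|\le R/2$ they have the following properties.

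(a) $\Delta=(1+o(1))\lambda$ and $\tilde Z=Z+O(\Theta^3\lambda)$.

(b) $\theta=\phi+\theta_0(z)+O_*(\epsilon e^{|\operatorname{Im}\phi|})$, with $\theta_0=O(\Theta)$.

(c) In the variables $(\theta,z)$, each map $Z(\theta,\cdot)$ is exact symplectic, and $\partial_\theta Z=D_zZ\cdot X_\lambda$. Moreover,
$$\lambda=f(z)e^{i\theta}+f^*(z)e^{-i\theta}+O_*(\epsilon^2e^{2|\operatorname{Im}\theta|}),\tag{4.1}$$
where $f=O_*(\epsilon)$ and $f^*(z)=\overline{f(\bar z)}$.

*Proof.* Let $\Psi(\tau)=\frac12+\frac12\tau(\tau^2+\Theta^6)^{-1/2}$. For a parameter $|\lambda|\le\Theta^{-7/2}$, change the equation for $J$ to
$$J'=-W_\tau-\lambda\Psi'(\tau).$$
This amounts to adding $\lambda\Psi$ to $W$ on the left and $\lambda(\Psi-1)$ on the right. Lemma 2 applies with $\mu=C(\Theta^2+|\lambda|\Theta^6)r^{-2}$.

Integrating $J'$ along the two half-orbits gives
$$\Delta_\lambda=-\lambda(1+o(1))+O(\Theta^{-4}).$$
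So $\partial_\lambda\Delta_\lambda=-1+o(1)$ on half the disc. Hence $\Delta_\lambda$ has a unique zero $\lambda(\phi,z)=O(\Theta^{-4})$. At this zero the two half-orbits form a single solution. Let $Z$ be its value of $z_+$.

Uniqueness shows that $\lambda$ and $Z$ are real, periodic and independent of the matching time. Cauchy's estimate in $\lambda$ gives (a).

Along this solution $\tau=\ell-\phi+O(\Theta)$. Define
$$\theta=\int_{\mathbb R}\big(1_{\ell>0}-\Psi(\tau)\big)d\ell,\qquad\mathcal S=\int_{\mathbb R}\big(J\tau'+\Gamma g'-J-W\big)d\ell.$$
Then $\theta-\phi$ and $\mathcal S$ are periodic, and $\theta-\phi=O(\Theta)$. Because $\kappa$ is arbitrary, the $k$-th Fourier coefficients of $\theta-\phi$, $\lambda$ and $Z$ are $O(\epsilon^{|k|(1-o(1))})$ for $k\ne0$. This proves (b). It also shows that $\theta$ can replace $\phi$ as a variable, with the same Fourier bounds.

The first variation formula reads
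$$Z^*(\Gamma\,dg)-\Gamma\,dg=d\mathcal S+\lambda\,d\theta.$$
At fixed $\theta$ this is exactness. Its exterior derivative gives $\partial_\theta Z=D_zZ\cdot X_\lambda$. Writing $Z=(g_+,\Gamma_+)$, it also gives
$$\oint\lambda\,d\theta=\oint\Gamma_+\,\partial_\theta g_+\,d\theta=O_*(\epsilon^2),$$
since the mean of $\Gamma_+$ does not contribute. This proves (4.1). ∎

## 5. The averaged dynamics

**Lemma 4.** Let $|\operatorname{Im}\theta|\le1$. Then $Z=z+O(\Theta^{-3})$ for $|\operatorname{Im}g|\le\log\Theta$. For $|\operatorname{Im}g|\le1$,
$$Z=z+(c_0\Gamma\Theta^{-3},0)+O(\Theta^{-4}),\qquad c_0>0.$$

*Proof.* Up to an error $O_*(\epsilon)$ we may take $\phi=0$. Then $\lambda=O_*(\epsilon)$, so Lemma 2 applies with $\mu=CN^2r^{-2}$, where $N=e^{|\operatorname{Im}g|}$. In particular $\tau=\ell+O(N^2/\Theta)$ and $J=O(\mu)$.

In the integral equation for $z$, replace $W$ by the value of $V$ at $\tau=\ell$, $E=0$, $L=L_0$. The error is $O(N^4\Theta^{-7})$. Next replace $V$ by its average $\bar V$ over the mean anomaly. One integration by parts bounds this error by $O(N^2\Theta^{-6})$.

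Expand $\bar V=\sum_{j+k\ge2}V_{jk}$, where $V_{jk}$ is a constant times $\langle q^j\bar q^k\rangle U^{-2j-1}\bar U^{-2k-1}$. Its norm in $L^1(d\tau)$ is at most
$$C^{j+k}\Theta^{1-2(j+k)}|e^{ig}|^{j-k}.$$
Moreover $\int V_{0k}\,d\tau=0$ for every $G$, because $\int(G-is)^{-2k}ds=0$. The same holds for $V_{k0}$.

Suppose $0\le\operatorname{Im}g\le\log\Theta$; the other sign is symmetric. The norm of $V_{02}$ is $O(\Theta^{-1})$ and that of $V_{03}$ is $O(\Theta^{-2})$. All other terms together have norm $O(\Theta^{-3})$. Picard iteration gives
$$Z-z=\int X_{\bar V}+\iint_{\tau'<\tau}DX_{\bar V}(\tau)X_{\bar V}(\tau')+O(\Theta^{-3}).$$
The single integral is $O(\Theta^{-3})$. Up to $O(\Theta^{-2})$ in $L^1$, the field $X_{\bar V}$ equals $X_{V_{02}}$ with $G$ frozen at $\Theta$. That is a fixed vector field times a function of $\tau$ with integral zero, so its double integral vanishes. This proves the first claim.

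For $|\operatorname{Im}g|\le1$, only $V_{11}$ contributes above order $\Theta^{-5}$. The second claim follows from
$$\int V_{11}\,d\tau=-\frac{\pi a_0a_1\mathsf a^2}{4G^3}\Big(5-\frac{3\Gamma^2}{L_0^2}\Big).\qquad∎$$

**Proposition 5.** There are a constant $B$ and real-analytic symplectic coordinates
$$(\gamma,I)=(g,\Gamma)+O(e^{|\operatorname{Im}g|}/\Theta),$$
holomorphic for $|\operatorname{Im}\gamma|\le Y:=\log\Theta-3B$, in which $Z$ has the form
$$\gamma_+=\gamma+\omega(I)+O_*(\epsilon),\qquad I_+=I-2\operatorname{Im}(f_\gamma e^{i\theta})+O_*(\epsilon^2).\tag{5.1}$$
Here $\omega(I)=c_0I\Theta^{-3}+O(\Theta^{-4})$. The formulas hold for real arguments, and their analytic continuations hold on a fixed complex neighbourhood.

*Proof.* Let $g\Gamma_++\mathcal F_\theta(g,\Gamma_+)$ generate $Z(\theta,\cdot)$. Let $\mathcal F$ be the mean of $\mathcal F_\theta$ in $\theta$, and let $S$ be the map it generates. Then $Z-S=O_*(\epsilon)$, and the mean of $Z-S$ is $O_*(\epsilon^2)$. Lemma 4 and the decay of Fourier coefficients in $g$ give, up to an additive constant,
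$$\Theta^3\mathcal F=\tfrac12c_0\Gamma^2+O(e^{|\operatorname{Im}g|}/\Theta).\tag{5.2}$$

We now apply Neishtadt's interpolation theorem, following the proof in [GV]. Use the variables $(g/B,\Gamma)$ on $|\operatorname{Im}g|\le\log\Theta-B$. By (5.2), the generating function $\mathcal F/B$ has gradient at most $\delta=C/(B\Theta^3)$.

Let $S_\nu$ be the map obtained by multiplying this function by $\nu$. Its formal logarithm $\sum\nu^jX_j$ consists of fields with single-valued Hamiltonians [HLW, §IX.3]. The field $X_j$ is the coefficient of $\nu^j$ in
$$\sum_{k\le j}\frac{(-1)^{k-1}}k(S_\nu^*-1)^k\,\mathrm{id}.$$
This sum is defined, and is $O(2^j)$, for $|\nu|\le c/(j\delta)$. Hence $|X_j|\le(Cj\delta)^j$.

The truncation of the logarithm at order $n$ is therefore small for $|\nu|\le c'/(n\delta)$, with $c'$ a small constant. Its time-one map agrees with $S_\nu$ to order $n$. Take $n=\lfloor c'/(3\delta)\rfloor$ and apply the Schwarz lemma at $\nu=1$. We obtain a Hamiltonian $K=\mathcal F+O(\Theta^{-6})$ on $|\operatorname{Im}g|\le\log\Theta-2B$ whose time-one map differs from $S$ by $O(e^{-cB\Theta^3})$. For large $B$ this is $O(\epsilon^3)$.

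By (5.2), the level curves of $K$ are graphs over $g$. Let $(\gamma,I)$ be the action-angle variables of $K$. They satisfy the stated estimate, and $S(\gamma,I)=(\gamma+\omega(I),I)+O(\epsilon^3)$.

Finally, Proposition 3(c) gives $\partial_\theta I_+=-\lambda_\gamma+O_*(\epsilon^2)$, and the mean of $I_+$ is $I+O_*(\epsilon^2)$. Integrating in $\theta$ gives (5.1). ∎

## 6. The first harmonic

With $\hat q$ evaluated at $L=L_0$, define the entire function of $w$
$$F(w,\Gamma)=\frac1{2\pi}\int_0^{2\pi}e^{-i\ell}\sum_ja_je^{\nu_jw\hat q(\ell)}\,d\ell.$$

**Proposition 6.** Put $\tilde f=fe^{G^3/3}$, $w=\Theta e^{ig}$ and $x=|w|$. For $1\le x\le\Theta^2$,
$$|\tilde f|\le\exp C(\Theta+x^{6/5}).$$
On each compact subset of $|w|>1$ there are holomorphic functions $\chi_1=O(\Theta)$ such that, uniformly,
$$\Theta^{1/2}e^{i\chi_1}\tilde f\to-i\sqrt{2\pi}\,F(w,\Gamma).$$

*Proof.* Work in chart II. When $w$ is restricted to a compact set, take $d$ constant.

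*Step 1: a coordinate on the unstable curve.* At time $0$, the set $\{y_-=0,\ z_-=z\}$ is a curve parametrized by $t$. Let $p(t)$ be the value of $t$ one period earlier. Then $p(t)=t-2\pi+O(\mu r^{2/3})$, so $p'=1+O(\mu r^{-1/3})$. The phase $\phi_-(t)=-\lim(p^n(t)+2\pi n)$ therefore has derivative $-1+o(1)$.

Put $t_1=-2id$, $\chi=t_1+\phi_-(t_1)=O(\Theta+d)$ and $u=\chi-\phi_-$. Then $u=t+o(|t-t_1|)$. So $u$ is a coordinate on the curve, covering the strip $|\operatorname{Re}u|\le10$, $-R-5\le\operatorname{Im}u\le-2d+5$. Advancing by one period adds $2\pi$ to $u$. In terms of the phase $\phi$ of chart I,
$$u=\chi-\phi-iG^3/3.\tag{6.1}$$

*Step 2: making the splitting periodic.* Let $y(u)$ be the value of $y_+$ on the curve. By (3.1), $y(u+2\pi)=e^{b(u)}y(u)$ with $|b(u)|\le C\mu(|u|)$. For $0<\operatorname{Re}u<2\pi$ put
$$\beta(u)=\pm\frac1{4\pi i}\int_{-i(R+2)}^{-i(2d-2)}b(v)\cot\frac{v-u}2\,dv.$$
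By deforming the contour, continue $\beta$ across both vertical sides, for $-R\le\operatorname{Im}u\le-2d$. For the appropriate sign, the residue theorem gives $\beta(u+2\pi)-\beta(u)=-b(u)$. Also $\beta=o(1)$, because $\int\mu=o(1)$. Hence
$$e^\beta y=\sum_k\alpha_ke^{-iku}\qquad\text{for }-R\le\operatorname{Im}u\le-2d.$$

*Step 3: comparison with chart I.* Where $r\asymp\Theta^3$, the functions $y_+$ of the two charts vanish on the same hypersurface. Both equal $J+O(\Theta^{-4})$ for $|J|\le c\Theta^{-2}$. Their ratio is thus $1+o(1)$, and $y=(1+o(1))\lambda$.

On the line $\operatorname{Im}u=-2d$ we have $|e^\beta y|\le1$, so $|\alpha_k|\le e^{2dk}$. On the line $\operatorname{Im}u=-R$, (6.1) gives $\operatorname{Im}\phi=O(\Theta^{12/5})$, so $y=O_*(\epsilon)$. Use the first bound for $k\ge2$ and the second for $k\le0$. At $u=-3iR/4$ we get
$$e^\beta y=\alpha_1e^{-iu}+O_*(\epsilon).$$
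At the same point, $|e^{i\theta}|=\epsilon^{-1/4+o(1)}$ and $\lambda=fe^{i\theta}+O_*(\epsilon^{5/4})$. Therefore
$$f=(1+o(1))\,\alpha_1\exp(-G^3/3-i\chi-i\theta_0)+O_*(\epsilon^{5/4}).$$
This proves the upper bound. Put $\chi_1=\chi+\theta_0$.

*Step 4: the limit of $\alpha_1$.* Let $w$ and $t$ be bounded and $J\to0$. Then $\Theta Q\to it$, $U\bar U\sim(2i\Theta t)^{1/2}$ and $\bar q/\bar Q\to0$. By (2.1),
$$\Theta^{1/2}W\to V_\infty(t,\ell)=2^{-1/2}\Big[(it)^{-1/2}-\sum_ja_j\big(it-\nu_jw\hat q(\ell)\big)^{-1/2}\Big].$$
We have $y=-\int W_t\,d\ell$ along the two half-orbits. These converge to unperturbed orbits on bounded time intervals, and $\Theta^{1/2}|W_t|\le Cr^{-3/2}$. By dominated convergence, on $\operatorname{Im}u=-2d$,
$$\Theta^{1/2}y(u)\to-\int_{\mathbb R}\partial_tV_\infty(u+\ell,\ell)\,d\ell.$$
Take the coefficient of $e^{-iu}$, using Hankel's formula
$$\int_{\mathbb R-2id}e^{it}\,\partial_t(it-a)^{-1/2}\,dt=-2i\sqrt\pi\,e^a\qquad(\operatorname{Re}a<2d).$$
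This gives $\Theta^{1/2}\alpha_1\to-i\sqrt{2\pi}\,F$. ∎

For real $I$, define
$$A=A(I)=\max_{\gamma\in\mathbb R}|f(\gamma,I)|,\qquad P=f/A,\qquad\Pi=ff^*/A^2,\qquad D=\Theta^{5/4}.$$
On the real circle $\Pi=|P|^2$. Primes on $P$ and $\Pi$ denote derivatives in $\gamma$.

**Proposition 7.** For large $\Theta$ and all real $I$ in our range:

(a) $A=\epsilon\,e^{O(\Theta^2)}$, and $|P|\le e^D$ for $|\operatorname{Im}\gamma|\le1$.

(b) $1-\min_{\mathbb R}\Pi\ge\exp(-\Theta^{5/2})$.

*Proof.* It suffices to show that every sequence of pairs $(\Theta,I)$ with $\Theta\to\infty$ has a subsequence on which the conclusions hold.

On the complex curve $I=\text{const}$ we have $\Gamma=I+O(1/w)$ for $C\le|w|\le\Theta$. By Montel's theorem we may assume that $\Gamma$ converges to a function $\Gamma_\infty(w)$. This function is holomorphic near $w=\infty$ and has a real value there.

*Claim: $F_\infty(w)=F(w,\Gamma_\infty(w))$ is not identically zero and has arbitrarily large zeros.*

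In the integral defining $F$, use the eccentric anomaly $u$ as variable. Shift the contour by
$$e^{iu}=\Big(\frac{L_0-\Gamma}{L_0+\Gamma}\Big)^{1/2}e^{iv},\qquad v\in\mathbb R.$$
Then $\hat q=\mathsf{ae}(\cos v-1)$ and $d\ell/dv=1-\cos v+i(\Gamma/L_0)\sin v$. The latter equals $2$ at $v=\pi$.

Also $w\,\mathsf e(\Gamma_\infty(w))=\mathsf e_\infty w+O(1)$ with $\mathsf e_\infty>0$. By Laplace's method at $v=\pi$, the $j$-th term of $F_\infty$ grows exponentially as $\nu_jw\to-\infty$ along the real axis. It stays bounded as $\nu_jw\to+\infty$. Since $\nu_0<0<\nu_1$, the function $F_\infty$ grows exponentially in both real directions.

On the other hand, $|F_\infty|\le e^{C|w|}$. If $F_\infty$ had no large zeros, it would have the form $w^ke^{bw+O(1)}$ near infinity. Such a function cannot grow exponentially in both directions. This proves the claim.

By Proposition 6 and Hurwitz's theorem, the region $0<\operatorname{Im}\gamma\le Y-1$ contains a zero of $f$. It also contains a point where $|\tilde f|\ge e^{-C\Theta}$.

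For $-1\le\operatorname{Im}\gamma\le Y$ we have $|\tilde f|\le\exp(C\Theta^{6/5})$. The three-lines theorem on $0\le\operatorname{Im}\gamma\le Y$ gives
$$\max_{\mathbb R}|\tilde f|\ge\exp(-C\Theta^{6/5}\log\Theta).$$
For $|\operatorname{Im}\gamma|\le1$ we have $G^3=(\Theta-I)^3+O(\Theta)$. This proves (a).

On the whole strip, Proposition 6 gives $|\Pi|\le\exp(C\Theta^{12/5})$. At the zero of $f$ we have $\Pi-1=-1$. The three-lines theorem now gives $\max_{\mathbb R}|\Pi-1|\ge\exp(-C\Theta^{12/5}\log\Theta)$, which proves (b). ∎

Call a real point $(\gamma,I)$ **good** if $|P|>e^{-\Theta^2}$ there. We record three consequences of (a).

**(P1)** On $\mathbb R$, $|P'|\le CD$ and $|\Pi''|\le CD^2$. This follows from $|P|\le e^{D|\operatorname{Im}\gamma|}$ and Cauchy's estimates.

**(P2)** For each $I$, the points that are not good form at most $CD$ arcs, each of length at most $\exp(-c\Theta^{3/4})$.

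The number of arcs is bounded by Jensen's formula on the cylinder, applied to $\Pi-e^{-2\Theta^2}$. An arc of length $l$ has harmonic measure at least $c/\log(10/l)$, seen from a real point where $\Pi=1$. The two-constants theorem then gives $\Theta^2/\log(10/l)\le CD$.

**(P3)** Let $H$ be periodic and holomorphic, with $|H|\le e^{CD}$ on $|\operatorname{Im}\gamma|\le\frac12$ and $\max_{\mathbb R}|H|\ge\exp(-C\Theta^{5/2})$. Then on every $C\Theta^{-3}$-dense subset of the circle, $|H|$ reaches half of its real maximum.

Indeed, the argument for (P1) gives $|H'|\le C\Theta^{5/2}\max_{\mathbb R}|H|$.

## 7. Excursions and crossings

From now on we use chart I with $|\operatorname{Im}g|\le1$, so that $\mu=Cr^{-2}$. The statements of Sections 7 and 8 also hold with time reversed, by the same proofs.

**Lemma 8.** (a) A real orbit leaving pericentre with $y_+=y\in(-\Theta^{-3},0)$ returns to pericentre after a time $(1+o(1))T(y)$. On return, $y_-=y(1+O(\Theta^{-4}))$, and the new $z_-$ equals the old $z_+$ up to $O(y)$.

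(b) For an integer $n\ge\Theta^5$, define $J_n\sim-\frac12n^{-2/3}$ by $T(J_n)=2\pi n$. There are holomorphic functions
$$\eta_n^\pm=J_n(1+o(1)),\qquad\zeta_n=O(J_n)$$
of $(\phi,\phi',z_+)$, for $|\phi|,|\phi'|\le10$, with the following property. The orbit with data $(\phi,\ y_+=\eta_n^+,\ z_+)$ at time $0$ makes one excursion. At time $2\pi n$, taken as the new origin of time, it has data $(\phi',\ y_-=\eta_n^-,\ z_-=z_++\zeta_n)$.

Near such data, the map $(\phi,\log|y_+|,z_+)\mapsto(\phi',\log|y_-|,z_-)$ and its inverse are $Cn$-Lipschitz on balls of radius $c/n$.

*Proof.* By the last part of Lemma 1(I), (3.1) holds during the outgoing half of the excursion. The same argument gives $z_+'=O(r^{-4/3}y_+)$. So during this half, $y_+$ changes by a factor $1+O(\Theta^{-4})$, $z_+$ changes by $O(y_+)$, and $\ell-\tau$ changes by $O(\Theta^{-1})$.

Near apocentre, $r\asymp|y|^{-3/2}$. There $y_\pm=J+O(|y|^3)$ and $z_\pm=z+O(|y|^{3/2})$. Replace $\tau$ by $\tau-T(J)$ and argue in the same way on the incoming half. This proves (a).

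For (b), let $H_\pm$ send $(\phi,\log(-y_\pm),z_\pm)$ at time $0$ to $(\ell-\tau,\log(-J),z)$ at time $\pm\pi n$. Consider complex domains of fixed size around $\log(-J_n)$. The estimates above show that $H_\pm-\mathrm{id}$ is holomorphic and $o(1)$ there, with last component $O(J_n)$.

The excursion map is $H_-^{-1}\circ\mathcal T\circ H_+$, where $\mathcal T$ adds $T(J)-2\pi n$ to the first coordinate. This gives the Lipschitz bounds.

Write $\Phi,\Phi'$ for the first components of $H_+,H_-$. The matching conditions say that $J=T^{-1}(2\pi n+\Phi'-\Phi)$ on both sides and that the values of $z$ agree. Given $(\phi,\phi',z_+)$, they form a contraction for $(\log(-y_+),\log(-y_-),z_-)$. Its fixed point gives $\eta_n^\pm$ and $\zeta_n$. ∎

Let $\mathcal R$ be the return map to the section $\tau=0$, in the coordinates $(\phi,y_-,z)$. It is real-analytic and symplectic where $-\Theta^{-3}<y_+<0$.

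A **crossing from $z$ to $z'$** is an orbit segment $p,\dots,\mathcal R^kp$, with $p=(\phi_0,0,z)$, such that
$$\mathsf h(\phi,z)=y_+\big(\mathcal R^k(\phi,0,z)\big)$$
changes sign at $\phi=\phi_0$, and $z'=z_+(\mathcal R^kp)$. The crossing is **regular** if, near $(\phi_0,z)$, the zero set of $\mathsf h$ is an analytic graph over $z$.

**Lemma 9.** (a) Given crossings from $z$ to $z'$ and from $z'$ to $z''$, there are crossings from $z$ that follow the first and then the second arbitrarily closely. In between they make an excursion with $y$ arbitrarily small and ellipse arbitrarily close to $z'$.

(b) Every crossing is a limit of regular crossings. Near a regular crossing, $z\mapsto z'$ is a local diffeomorphism. The regular crossings are the same for both directions of time.

*Proof.* (a) Take a one-sided neighbourhood of $\phi_0$ on which $\mathsf h<0$, and apply $\mathcal R^{k+1}$. By Lemma 8(a), along the image we have $y_-\to0$ and $z\to z'$, while the lifted phase tends to infinity. So the image contains arcs converging to any given arc of the circle $\{y_-=0,\ z=z'\}$. On such arcs the function defining the second crossing takes both signs. Being analytic, it has a zero at which it changes sign.

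(b) By Weierstrass preparation, for $z$ outside a proper analytic set, the nearby real zeros of $\mathsf h$ are analytic graphs of constant multiplicity. One of them has odd multiplicity. This gives regular crossings nearby.

The symplectic form restricts to $z_\pm^*(d\Gamma\wedge dg)$ on $\{y_\pm=0\}$, as one sees by letting $\ell\to\pm\infty$. So $z\mapsto z'$ preserves area.

At a regular crossing, the hypersurfaces $\{y_-=0\}$ and $\{y_+\circ\mathcal R^k=0\}$ meet exactly in a smooth surface. Write both as graphs over a common hyperplane. Their difference changes sign across this surface, and this condition is symmetric in the two hypersurfaces. The curves $z_+=\text{const}$ are transverse to the surface, since $z\mapsto z'$ is a local diffeomorphism. Hence $y_-$ changes sign along them. ∎

By induction from its end, any finite chain of crossings can be concatenated as in (a).

## 8. Drift

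**Lemma 10.** Let $z=(\gamma,I)$ be good, and choose a sign $\pm$. There are $N\asymp\Theta^3$ and a crossing from $z$ to a good point $(\gamma',I')$ with
$$\gamma'=\gamma+N\omega(I)+O_*(\epsilon),\qquad\pm(I'-I)=\epsilon^{1+o(1)}.$$

*Proof.* Put $\gamma_k=\gamma+k\omega(I)$. By (P1) we can choose $N$ with $2\pi\le N|\omega|\le5\pi$ and $|P(\gamma_{N-1})|,|P(\gamma_N)|\ge\frac12$.

By (P2), at most $CD$ of the points $\gamma_0,\dots,\gamma_{N-1}$ are not good. Since $D\ll\Theta^2/\log\Theta$, there is $\alpha\in[e^{-2\Theta^2},e^{-\Theta^2}]$ such that no $|P(\gamma_k)|$ lies in $(\alpha\Theta^{-10},\alpha)$.

Call passage $k$ *strong* if $|P(\gamma_k)|\ge\alpha$, and *weak* otherwise. The first and last passages are strong. Put $\eta=A\alpha\Theta^{-5}$ if there is a weak passage, and $\eta=\epsilon^2$ otherwise.

At a strong passage, $\operatorname{Re}(f(\gamma_k,I)e^{i\theta})$ has two zeros in $\theta$. By (5.1), their leading contributions to $I_+-I$ are $2\partial_\gamma|f|$ and $-2\partial_\gamma|f|$. Let $\theta_k$ be the zero whose contribution has the desired sign.

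*Construction of the crossing.* We select nested arcs of the circle $\{y_-=0,\ z_-=z\}$. After each strong passage but the last, $y_+$ will stay in $[-2\eta,-\eta]$ on the arc and take both extreme values. Throughout, the ellipse at passage $k$ is $(\gamma_k,I)+O_*(\epsilon)$. So we may evaluate $f$ and $f_\gamma$ at $(\gamma_k,I)$, with error $O_*(\epsilon^2)$.

At a weak passage, $|\Delta|\le C\eta\Theta^{-5}$. By Lemma 8(a), a whole run of weak passages changes $y$ by $o(\eta)$. Hence the arrival times at the next strong passage vary by at least $c\eta^{-3/2}$ along the arc.

We can therefore select a subarc on which $\theta$ sweeps $[\theta_k-1,\theta_k+1]$ modulo $2\pi$. This is also possible at $k=0$. At the ends of the subarc, $y_+=y_-+\Delta$ has opposite signs and modulus at least $A\alpha\gg\eta$.

If $k<N-1$, select a further subarc on which $y_+$ runs across $[-2\eta,-\eta]$. If $k=N-1$, select a zero of $y_+$ at which it changes sign. In both cases $|\Delta|\le3\eta$ on the selection, so
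$$\theta=\theta_k+O\big(\eta/(A\alpha)\big)+O_*(\epsilon).$$
This produces a crossing. It ends at a good point, because $|P(\gamma_N)|\ge\frac12$.

*The change of $I$.* The leading gain at a strong passage is $2|\partial_\gamma|f||\ge A|\Pi'(\gamma_k)|$.

Suppose there is no weak passage. Then all errors are $O_*(\epsilon^2)$. By Proposition 7(b) and (P3), some $|\Pi'(\gamma_k)|$ is at least $c\exp(-\Theta^{5/2})$. The total gain is thus at least $\epsilon^{1+o(1)}$.

Suppose there is a weak passage. Then $\int_0^{2\pi}|\Pi'|\ge1$. Since $D^2=o(\Theta^3)$, (P1) gives $\sum_k|\Pi'(\gamma_k)|\ge c\Theta^3$. There are at most $CD$ weak passages. Each removes at most $CD$ from this sum and changes $I$ by at most $CAD$. The remaining errors are $O(AD\Theta^{-5}+\Theta^3\eta)$ per passage. The total gain is at least $A(c\Theta^3-CD^2)\ge A$.

In both cases the total change of $I$ is $O_*(\epsilon)$. ∎

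## 9. Local control and the proof of Theorem A

Choose $I_0$ with $|\omega(I_0)|=2\pi/N_0$ for an integer $N_0\asymp\Theta^3$. By (P2), we can choose $\gamma_0$ so that all the points $(\gamma_j,I_0)$, with $\gamma_j=\gamma_0+j\omega(I_0)$, are good.

Proposition 6 gives $|\nabla f|\le\epsilon e^{C\Theta^2}$. So on the polydiscs of radius $\exp(-\Theta^{5/2})$ about these points, $f$ has relative variation $o(1)$ and modulus $\epsilon^{1+o(1)}$. There $\lambda$ has two simple zeros in $\theta$. They define crossings $z\mapsto S_\sigma(z)$, with $\sigma=\pm1$.

In the local coordinates $\xi=\gamma-\gamma_j$ and $v=I-I_0$, these maps are
$$\xi_+=\xi+\omega_1v+O(v^2)+O_*(\epsilon),\qquad v_+=v+\sigma b(\gamma,I)+O_*(\epsilon^2).\tag{9.1}$$
Here $b=2\partial_\gamma|f|$, and $\omega_1=\omega'(I_0)\asymp\Theta^{-3}$ is positive. The $O_*$ bounds persist under differentiation.

Put $\mathbf b_j=(b_j,b_j')=(b,\partial_\gamma b)(\gamma_j,I_0)$. We claim that for every unit vector $\mathbf n=(n_1,n_2)$,
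$$\max_j|\langle\mathbf n,\mathbf b_j\rangle|\ge\epsilon^{1+o(1)}.\tag{9.2}$$
Indeed, $n_1b+n_2\partial_\gamma b=A\Pi^{-3/2}H$, where
$$H=n_1\Pi\Pi'+n_2\big(\Pi\Pi''-\tfrac12\Pi'^2\big).$$
Let $\beta=\exp(-\Theta^{5/2})$. Since $\int H=-\frac32n_2\int\Pi'^2$, Proposition 7(b) gives $\max|H|\ge c|n_2|\beta^2$. It also gives $\max|H|\ge c|n_1|\beta-C|n_2|D^2$. Hence $\max|H|\ge\beta^4$, and (P3) proves (9.2).

**Lemma 11.** Fix $\kappa>0$. Suppose that $|\mathbf s_0|\le2\epsilon^{0.95}$ and
$$\mathbf s_{k+1}=\mathbf s_k+\sigma_k\mathbf b_k+O(\epsilon^{1+\kappa}),\qquad\sigma_k\langle\mathbf s_k,\mathbf b_k\rangle\le O_*(\epsilon^2).$$
Then $|\mathbf s_k|\le3\epsilon^{0.95}$ as long as these relations hold. The same is true for scalars, with $b_k$ in place of $\mathbf b_k$.

*Proof.* We have
$$|\mathbf s_{k+1}|^2\le|\mathbf s_k|^2-2|\langle\mathbf s_k,\mathbf b_k\rangle|+O_*(\epsilon^2+|\mathbf s_k|\epsilon^{1+\kappa}).$$
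In $N_0$ steps, $\mathbf s$ moves by $O_*(\epsilon)$. By (9.2), its norm decreases over any $N_0$ steps that start with $|\mathbf s|\ge\epsilon^{0.95}$. ∎

Let $\mathcal B$ be the union over $j$ of the boxes $|\xi|,|v|<\epsilon^{0.95}$. Put $p_0=\epsilon^{0.6}$ and $s=v+p_0\xi$. As long as
$$|\xi|\le4\epsilon^{0.35},\qquad|v|\le7\epsilon^{0.95},\tag{9.3}$$
formula (9.1) gives
$$s_+=s+\sigma b_j+O_*(\epsilon^{1.35}),\qquad\xi_+=(1-\omega_1p_0)\xi+\omega_1s+O_*(\epsilon).$$
The second relation propagates (9.3) while $|s|\le3\epsilon^{0.95}$. We conclude:

**(C)** An orbit starting in $\mathcal B$ satisfies (9.3) forever if its signs are chosen as in Lemma 11. This remains true if errors $O(\epsilon^{1+\kappa})$ are added at each step. It also holds for the inverse maps, with $-p_0$ in place of $p_0$.

**Lemma 12.** For any nonempty open sets $\mathcal U,\mathcal V\subset\mathcal B$, some composition of the maps $S_\pm$ sends a point of $\mathcal U$ into $\mathcal V$.

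*Proof.* Take a short segment of slope $dv/d\xi=p_0$ in $\mathcal U$, and mark its midpoint. Iterate it, discarding the points whose $\xi$-distance from the marked point exceeds $\epsilon^{0.3}$.

Differentiate (9.1). As long as the slope $p$ is comparable to $p_0$, we get
$$p_+=p-\omega_1p^2+\sigma b_j'+O_*(\epsilon^{1.3}),\qquad d\xi_+/d\xi=1+\omega_1p+O_*(\epsilon).$$
Choose the signs by Lemma 11, applied to $\mathbf s=(s,\ p-p_0)$ at the marked point. The marked point then satisfies (9.3), and its slope is $p_0+O(\epsilon^{0.95})$.

The difference between any other slope and the marked slope is multiplied by at most $1-\omega_1p_0$, with error $O_*(\epsilon^{1.3})$. So it stays below $\epsilon^{0.65}$. Meanwhile, lengths grow by a factor at least $1+\omega_1p_0/2$.

Hence all sufficiently late images contain a graph over $|\xi|\le\frac12\epsilon^{0.3}$ of slope $(1+o(1))p_0$ that meets the region (9.3). In the same way, all sufficiently late preimages of $\mathcal V$ contain such a graph of slope $-(1+o(1))p_0$. Take one of each with the same index $j$. They intersect, because $p_0\epsilon^{0.3}\gg\epsilon^{0.95}$. ∎

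*Proof of Theorem A.* Let $\mathcal G$ be the set of interior points $(\gamma,I)$ of $\mathbb T\times\mathcal I$ for which both $(\gamma,I)$ and $(\gamma-\omega(I),I)$ are good. The area bound follows from (P2).

*Step 1: there is a regular crossing between any two nonempty open subsets of $\mathcal G$.*

Start from any point of $\mathcal G$. Use Lemma 10 repeatedly to bring $I$ within $\epsilon^{0.99}$ of $I_0+\epsilon^{0.96}$, and then to keep it there. Each further application advances $\gamma$ modulo $\omega(I_0)$ by an amount comparable to $\epsilon^{0.96}$. So we eventually reach $\mathcal B$.

By Lemma 9, the crossings starting in a given open set therefore have endpoints that fill an open subset of $\mathcal B$. With time reversed, the crossings ending in a given open set have starting points that fill an open subset of $\mathcal B$. Lemma 12 joins these two subsets, and Lemma 9 concatenates the result.

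*Step 2: passage to the limit.*

Call a regular crossing *admissible* if both of its ends lie in $\mathcal G$. Let $p$ be a point of an admissible crossing, let $\mathcal V\subset\mathcal G$ be open and nonempty, and let $\eta>0$.

The endpoints of nearby crossings fill an open set. By Step 1, we can go from this set to $\mathcal V$, and from there on to $\mathcal G$. Lemma 9 then gives an admissible crossing through a point arbitrarily close to $p$, whose future contains an excursion with $z\in\mathcal V$ and $|y|<\eta$. Having such an excursion is an open condition on the point. The same argument applies to the past.

Enumerate all choices of a basic open set $\mathcal V$, a number $\eta=1/n$ and a direction of time. Choose nested closed balls, centred at points of admissible crossings, on which these conditions hold in turn. A point in their intersection has the required orbit. ∎

## 10. Proof of Theorem B

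Fix a small $\kappa>0$ and put $n_*=\lceil\epsilon^{-3(1+\kappa)/2}\rceil$. Then $|J_n|\le\epsilon^{1+\kappa}$ for all $n\ge n_*$.

**Lemma 13.** Let $z_0\in\mathcal B$, and let $(n_k)_{k\in\mathbb Z}$ be integers with $n_k\ge n_*$. There is an orbit with $z_-=z_0$ at passage $0$ whose $k$-th excursion is as in Lemma 8(b), with $n=n_k$.

*Proof.* Number the points $\gamma_j$ so that $z_0$ lies near $(\gamma_0,I_0)$, and first fix arbitrary signs $\sigma_k$. We look for $z_k$ near $(\gamma_k,I_0)$, and for $\phi_k\in[-4,4]$ near the zero of $\lambda$ that defines $S_{\sigma_k}$.

Use $x_k=\epsilon^{-\kappa/2}\Delta(\phi_k,z_k)$ in place of $\phi_k$. Since $|\partial_\phi\Delta|=\epsilon^{1+o(1)}$ there, for $|x_k|\le\epsilon$ we have
$$\partial_x\phi_k=O_*(\epsilon^{-1+\kappa/2}),\qquad\partial_z\phi_k=O_*(1),\qquad\tilde Z=S_{\sigma_k}(z_k)+O_*(\epsilon^{\kappa/2}x_k).$$
By (3.2) and Lemma 8(b), the orbit equations are
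$$x_k=\epsilon^{-\kappa/2}\big(\eta^+_{n_k}-\eta^-_{n_{k-1}}\big),\qquad z_{k+1}=\tilde Z(\phi_k,z_k)+\zeta_{n_k}.$$
In local coordinates, write them as
$$x_k=\mathcal X_k,\qquad z_{k+1}=\mathsf Lz_k+\mathcal Y_k,\qquad\mathsf L(\xi,v)=(\xi+\omega_1v,v).$$

The functions $\mathcal X_k$ and $\mathcal Y_k$ depend only on the unknowns with indices $k-1,k,k+1$. On the boxes $|x|\le\epsilon$, $|\xi|\le\epsilon^{0.3}$, $|v|\le\epsilon^{0.9}$, they have Lipschitz constants $o(1)$. They also satisfy
$$\mathcal X_k=O(\epsilon^{1+\kappa/2}),\qquad\mathcal Y_k=S_{\sigma_k}(z_k)-\mathsf Lz_k+O_*(\epsilon^{1+\kappa/2})=O_*(\epsilon).$$
Extend them to all real arguments by composing with the nearest-point projection onto the boxes.

For $k<0$, write the second equation as $z_k=\mathsf L^{-1}(z_{k+1}-\mathcal Y_k)$. With $z_0$ fixed, the system is a contraction in the norm $\sup_k4^{-|k|}|(x_k,z_k)|$. So it has a unique solution for every choice of signs. Changing only the signs with $|k|\ge K$ changes the unknowns with $|k|\le K$ by $O_*(\epsilon)$.

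Now choose $\sigma_{\pm K}$ by induction on $K$. At each stage use the rule of Lemma 11, applied to the solution whose undecided signs are all $+1$. Later choices move the relevant points by $O_*(\epsilon)$, which that lemma permits.

By (C), the final solution satisfies (9.3) for all $k$. The projections are therefore inactive, and the solution is a true orbit. ∎

*Proof of Theorem B.* We first treat $X,Y\in\{OS,B\}$.

Let each $n_k$ be an arbitrary multiple of 10 in $[n_*,2n_*]$. This gives $\mathcal N\asymp n_*$ choices at each step. In a direction of time that is to be oscillatory, override this choice by $n_k=10(n_*+|k|)$ whenever $|k|$ is a square.

The orbits of Lemma 13 then lie in $X^-\cap Y^+$. Let $\mathcal K$ be the set of their points at passage $0$. It lies in the four-dimensional section $\ell=0$.

By (3.2), the change of coordinates $(\phi,\log|y_-|,z_-)\mapsto(\phi,\log|y_+|,z_+)$ at passage $k$ has local Lipschitz constant $O_*(\epsilon)/|J_{n_k}|$. Its inverse has the same bound with $n_{k-1}$. The excursion contributes a factor $Cn_k$.

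So an ordinary step expands distances, in either direction of time, by at most
$$\Lambda=\epsilon^{1-o(1)}n_*^{5/3}=\epsilon^{-(3+5\kappa)/2-o(1)}.$$
For fixed $\Theta$, the exceptional steps with $|k|\le K$ contribute a total factor $\exp O(\sqrt K\log K)$.

It follows that two points of $\mathcal K$ at distance less than $\Lambda^{-K}\exp(-O(\sqrt K\log K))$ stay close for $K$ passages in both directions. Their passage times differ by bounded amounts, smaller than $20\pi$. Since the $n_k$ are multiples of 10, the two points have the same $n_k$ for $|k|<K$.

Consider the map $p\mapsto(z_0,(n_k))$ from $\mathcal K$ onto the product of $\mathcal B$ with the sequence space. Give this product the measure area × uniform Bernoulli. A subset of $\mathcal K$ of small diameter $\varrho$ has an image of measure at most $\varrho^s$, for any fixed $s<2+2\log\mathcal N/\log\Lambda$. Summing over a cover of $\mathcal K$ gives
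$$\dim_H\mathcal K\ge2+2\,\frac{\log\mathcal N}{\log\Lambda}=2+2\,\frac{3+3\kappa}{3+5\kappa}-o(1).$$

*Hyperbolic-elliptic ends.* For a hyperbolic-elliptic past, keep only the equations with $k\ge0$. Replace $\eta^-_{n_{-1}}$ by a free parameter $y\in(0,\epsilon^{1+\kappa})$.

By (3.1), the backward orbit reaches $|Q|\asymp1/y$ with $E=(1+o(1))y$. From there on the body recedes almost radially, and $|dE|\le C|Q|^{-4}d|Q|$. So $E$ changes by only $O(y^3)$, and the elements of the binary change by $O(y^{3/2})$. The orbit therefore lies in $HE^-$.

The same covering argument, applied to $(z_0,y,(n_k)_{k\ge0})$, gives dimension at least $3+\log\mathcal N/\log\Lambda$. A hyperbolic-elliptic future is symmetric. Finally, $HE^-\cap HE^+$ contains the open set where $y_-$ and $y_+$ are both small and positive.

*Conclusion.* Since $\kappa$ is arbitrary, in every case the dimension in the section tends to 4 as $\Theta\to\infty$. Adding the flow direction gives the statement about reduced energy levels.

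The bound holds for every sufficiently large $\Theta$, so Eilenberg's inequality [F, 2.10.25] adds one dimension for $\Theta$. Scaling, rotation, translation and Galilean boosts preserve Chazy's classes and add $1+1+2+2$ dimensions. Letting $\Theta\to\infty$, we obtain $\dim_H(X^-\cap Y^+)=12$. ∎

## References

[Al] V. M. Alekseev, *Quasirandom dynamical systems I–III*, Mat. Sb. (1968–69).

[Ar] V. I. Arnold, *Instability of dynamical systems with many degrees of freedom*, Dokl. Akad. Nauk SSSR 156 (1964).

[BB] M. Berti, P. Bolle, *Arnold's diffusion in nearly integrable isochronous Hamiltonian systems*, arXiv:math/0011017.

[CFG] A. Clarke, J. Fejoz, M. Guardia, *Why are inner planets not inclined?*, Publ. Math. IHÉS 141 (2025).

[CG] M. Capiński, M. Gidea, *Arnold diffusion in the full three-body problem*, arXiv:2504.09273.

[DKRS] A. Delshams, V. Kaloshin, A. de la Rosa, T. M. Seara, *Global instability in the restricted planar elliptic three body problem*, Comm. Math. Phys. 366 (2019).

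[DLS] A. Delshams, R. de la Llave, T. M. Seara, *Geometric properties of the scattering map of a normally hyperbolic invariant manifold*, Adv. Math. 217 (2008).

[Du] P. Duarte, *Plenty of elliptic islands for the standard family of area preserving maps*, Ann. Inst. H. Poincaré C 11 (1994).

[F] H. Federer, *Geometric Measure Theory*, Springer, 1969.

[GaMP] M. Garrido, P. Martín, J. Paradela, *Parabolic saddles and Newhouse domains in celestial mechanics*, Comm. Math. Phys. 406 (2025).

[GK] A. Gorodetski, V. Kaloshin, *On the Hausdorff dimension of oscillatory motions in three-body problems*, arXiv:2610.25750.

[GMPS] M. Guardia, P. Martín, J. Paradela, T. M. Seara, *Hyperbolic dynamics and oscillatory motions in the 3 body problem*, arXiv:2207.14351.

[GMS] M. Guardia, P. Martín, T. M. Seara, *Oscillatory motions for the restricted planar circular three body problem*, Invent. Math. 203 (2016).

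[GP] M. Guardia, J. Paradela, *Partially hyperbolic dynamics in the 3-body problem*, arXiv:2512.02133.

[GPS] M. Guardia, J. Paradela, T. M. Seara, *A degenerate Arnold diffusion mechanism in the restricted 3-body problem*, arXiv:2302.06973.

[GV] V. Gelfreich, A. Vieiro, *On exponentially accurate approximation of a near the identity map by an autonomous flow*, arXiv:2411.03188.

[HLW] E. Hairer, C. Lubich, G. Wanner, *Geometric Numerical Integration*, 2nd ed., Springer, 2006.

[Mo] R. Moeckel, *Symbolic dynamics in the planar three-body problem*, Regul. Chaotic Dyn. 12 (2007).

[Si] K. Sitnikov, *The existence of oscillatory motions in the three-body problem*, Soviet Phys. Dokl. 5 (1960).
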